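# Depinning of half-space directed polymers with general weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [15], Kardar predicted that bulk disorder weakens the binding of a directed polymer to an attractive wall, and he located the depinning transition by a replica computation. The transition has since been located rigorously for a few exactly solvable environments. We prove his prediction for the lattice polymer with general i.i.d. weights. For every nonconstant weight law with an exponential moment, and at every inverse temperature $\beta$, the critical wall reward is strictly larger than its annealed value $0$. As $\beta\to0$ it is asymptotic to $\sigma^2\beta^2$, where $\sigma^2$ is the variance of the weights, and the rescaled excess free energy converges to Kardar's quadratic law. For weights with an exponential-type upper tail, the shift persists at zero temperature.

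## 1. Introduction

The half-space directed polymer was proposed by Kardar [15, 16] as a model for a domain wall near the edge of a planar magnet with impurities. The edge attracts the interface, while entropy and the impurities pull it into the bulk. See [6] for background on directed polymers.

Let $\xi(t,z)$, for $t\ge0$ and $t+z$ even, be i.i.d. random variables with variance $\sigma^2>0$ and $\mathbb E e^{c|\xi|}<\infty$ for some $c>0$. For $\beta>0$, put $\omega(t,z)=e^{\beta\xi(t,z)}$. A *path* is a sequence $\pi$ with $\pi_0=0$ and $|\pi_{t+1}-\pi_t|=1$. For even $n$ and $u\in\mathbb R$, define
$$
Z_n=\sum_{\pi:\,\pi_n=0}\ \prod_{t<n}\omega(t,\pi_t),\qquad
Z_n^+(u)=\sum_{\pi\ge0:\,\pi_n=0}(2e^u)^{N(\pi)}\prod_{t<n}\omega(t,\pi_t),
$$
where $N(\pi)=\#\{0\le t<n:\pi_t=0\}$. The factor $2$ makes $u=0$ correspond to the reflected random walk. By superadditivity, the *free energies*
$$
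f=\lim_{n\to\infty}\frac1n\mathbb E\log Z_n,\qquad f^+(u)=\lim_{n\to\infty}\frac1n\mathbb E\log Z_n^+(u)
$$
exist. The function $f^+$ is convex and nondecreasing. Concatenating long bridges that stay away from the wall shows that $f^+\ge f$. The *critical point* is
$$
u_c(\beta)=\sup\{u:f^+(u)=f\}.
$$
Below it, the polymer spends a vanishing fraction of its time at the wall. Above it, this fraction is positive. Without disorder, and hence also in the annealed model, the critical point is $0$.

Kardar's calculation concerns the continuum model. In our notation it predicts that, for weak disorder,
$$
u_c\approx\sigma^2\beta^2,\qquad f^+(u)-f\approx\tfrac12(u-\sigma^2\beta^2)_+^2. \tag{1.1}
$$
For the half-line KPZ equation, this is the statement that the transition occurs at boundary parameter $-1/2$ instead of $0$.

The critical point is known for geometric, Poisson and exponential last passage percolation [1, 2], and for the half-space log-gamma polymer [3, 14]. For these models much finer information is available; see [8, 9]. All of these results rest on exact formulas.

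Less is known for general weights. Folding a full-space path at the origin and applying Jensen's inequality gives $u_c\ge0$. Ginsburg [12] proved pinning and Gaussian fluctuations under the hypothesis $f^+>f$, but his results do not determine when this hypothesis holds. Wu [21] proved convergence to the half-line stochastic heat equation on time scales of order $\beta^{-4}$. Such a limit cannot bound $u_c$ from below, since it does not see an excess free energy which is positive but $o(\beta^4)$.

When the disorder lives only on the wall, the critical point shifts by an amount exponentially small in $\beta^{-2}$ [5, 11]. The proofs show that the quenched free energy equals the annealed free energy of the unpinned chain. This route is closed here, because $f$ is strictly below its annealed value for every $\beta>0$ [7].

In this paper we prove that $u_c(\beta)>0$ for every weight law and every $\beta>0$, and we establish (1.1). To our knowledge, neither statement was known outside the solvable families.

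## 2. Main results

Define
$$
\kappa(\beta)=\inf_{r\in\mathbb R}\mathbb E\big(1-e^{-\beta|\xi-r|}\big)^2 .
$$
The expectation is a continuous, strictly positive function of $r\in[-\infty,\infty]$, so $\kappa(\beta)>0$. After division by $\beta^2$, it increases to $\mathbb E(\xi-r)^2\ge\sigma^2$ as $\beta\downarrow0$. By compactness,
$$
\kappa(\beta)\ge\tfrac12\sigma^2\beta^2\quad\text{for all small }\beta. \tag{2.1}
$$

**Theorem 2.1.** *There is an absolute constant $c>0$ such that $u_c(\beta)\ge c\,\kappa(\beta)>0$ for every $\beta>0$.*

At weak disorder we obtain the exact constant, which depends on the weights only through their variance.

**Theorem 2.2.** *We have*
$$
\lim_{\beta\to0}\frac{u_c(\beta)}{\sigma^2\beta^2}=1 .
$$
*Moreover, for every $a\in\mathbb R$,*
$$
\lim_{\beta\to0}\frac{f^+(a\sigma^2\beta^2)-f}{\sigma^4\beta^4}=\frac12(a-1)_+^2 .
$$

For the zero temperature model, let
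$$
\ell=\lim_n\frac1n\mathbb E\max_{\pi_n=0}\sum_{t<n}\xi(t,\pi_t),\qquad
\ell^+(v)=\lim_n\frac1n\mathbb E\max_{\pi\ge0,\ \pi_n=0}\Big(vN(\pi)+\sum_{t<n}\xi(t,\pi_t)\Big).
$$

**Theorem 2.3.** *Suppose that for some $\tau\in(0,1)$,*
$$
\mathbb P(\xi>r+1)\ge\tau\,\mathbb P(\xi>r)\quad\text{for all }r\in\mathbb R. \tag{2.2}
$$
*Then $u_c(\beta)\ge\tau\beta-\log2$ for every $\beta>0$, and $\ell^+(v)=\ell$ for every $v\le\tau$.*

This contrasts with the slow bond problem, where an arbitrarily weak reinforcement of a line in the full plane changes the time constant of exponential last passage percolation [4].

**Remark 2.1.** The path alternating between $0$ and $1$ gives $u_c\le\log2+2\beta(\ell-\mathbb E\xi)$. Under (2.2), the three theorems therefore show that $u_c(\beta)$ is of order $\min(\beta^2,\beta)$ on the whole range $0<\beta<\infty$.

**Remark 2.2.** We do not determine the order of the transition at fixed $\beta$. We also leave open the zero temperature problem for laws, such as the Gaussian, that violate (2.2).

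All three theorems rest on an inequality for the full-space polymer. To state it, fix $n$ and consider any positive independent weights $\omega(t,z)$, $0\le t\le n$, with $\mathbb E|\log\omega(t,z)|<\infty$ and with a law depending only on $t$. We call the set of sites with time coordinate $t$ *row $t$*. The point-to-line partition functions are given by
$$
V_n(z)=\omega(n,z),\qquad V_t(z)=\omega(t,z)\big(V_{t+1}(z-1)+V_{t+1}(z+1)\big).
$$

**Definition 2.1.** A *profile* at time $t$ is a nonzero, finitely supported function $H\ge0$ on row $t$. We write
$$
\langle H,V_t\rangle=\sum_zH(z)V_t(z),\qquad \mathcal F_t(H)=\mathbb E\log\langle H,V_t\rangle .
$$
A *cut* is an integer $c$ with $c+t$ odd. The *contraction* of $H$ at $c$ merges the two entries next to the cut and closes the gap:
$$
H^c(z)=\begin{cases}H(z-2),&z\le c-1,\\ H(c-1)+H(c+1),&z=c+1,\\ H(z),&z\ge c+3.\end{cases}
$$

**Theorem 2.4.** *For every profile $H$ and every cut $c$, we have $\mathcal F_t(H)\ge\mathcal F_t(H^c)$.*

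Section 4 proves this together with an exact formula for the difference. Throughout, $C$ and $c$ denote positive constants which may change between lines; where $c$ is a cut, this will be clear from context.

## 3. Ideas behind the proof

We pass from the full-space model to the half-space model by a Lindeberg replacement in time, installing the wall one step at a time. It suffices to show that each step does not increase the expected logarithm of the partition function, up to an error that can be made arbitrarily small.

At $u=0$, one step of the wall moves the mass that would have gone to $-1$ over to $+1$. This is a contraction, so it has a cost by Theorem 2.4. If $p$ is the polymer probability of the forbidden step, a small reward $u$ returns about $2u\,\mathbb Ep$. The task is thus to bound the cost below by a multiple of $\mathbb Ep$. The estimate must be relative, since $\mathbb Ep$ can be arbitrarily small.

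To compute the cost, we move the mass on the two sites next to the cut onto one of them, at random and without changing its mean. The other site is now empty. If we delete it, the row that remains is still i.i.d. Repeating this in every row deletes a random column from the environment. The cost of the contraction is then exactly a sum of Jensen gaps, one for each row.

Each gap is roughly $\frac12\theta^2Q$. Here $\theta$ is the relative difference of $V_t$ across the cut, and $Q$ is roughly the variance of the change in the polymer mass to the left of the cut. That mass starts at $p$ and ends near $0$ or $1$, so the terms $Q$ add up to about $p(1-p)$.

One random weight is enough to keep $\theta$ away from zero, which gives Theorem 2.1. For small $\beta$, we show that $\theta^2$ is on average at least $(4-o(1))\sigma^2\beta^2$, whatever the environment does outside a thin strip. The cost is then about $2\sigma^2\beta^2\,\mathbb Ep$ or more, which balances the reward at $u=\sigma^2\beta^2$.

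Several ingredients have precedents.

- Estimating replacement errors by conditioning on the weights outside a strip in which the disorder is perturbative is a technique of Ransford [19], who used it to compare general polymers with the log-gamma polymer.
- Theorem 2.4 is analogous to Liggett's theorem that spreading out the initial set helps the one-dimensional contact process survive [17, Chapter VI].
- The deleted column follows a polymer competition interface, as in [10].
- A related telescoping of two-replica quantities appears in the work of Gu and Quastel [13] on the KPZ equation with Gaussian noise.

## 4. Removing a column from the environment

We work in the setting of Definition 2.1. Let
$$
(T_tH)(z)=\omega(t,z-1)H(z-1)+\omega(t,z+1)H(z+1).
$$
Then $\langle H,V_t\rangle=\langle T_tH,V_{t+1}\rangle$ for $t<n$, and so
$$
\mathcal F_t(H)=\mathbb E\,\mathcal F_{t+1}(T_tH). \tag{4.1}
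$$

Given a profile $H_t$ and a cut $c_t$, put
$$
x=H_t(c_t-1),\quad y=H_t(c_t+1),\quad w_1=\frac x{x+y},\quad w_2=\frac y{x+y}.
$$
If $x+y=0$, take $w_1=w_2=1/2$. Using independent extra randomness, define a profile $\widetilde H_t$ and a new cut as follows.

1. With probability $w_1$, replace the entries $(x,y)$ by $(x+y,0)$ and set $c_{t+1}=c_t+1$.
2. With probability $w_2$, replace them by $(0,x+y)$ and set $c_{t+1}=c_t-1$.

In both cases $\widetilde H_t(c_{t+1})=0$. If $t<n$, set $H_{t+1}=T_t\widetilde H_t$ and continue. Note that $(H_t,c_t,\widetilde H_t,c_{t+1})$ is independent of the rows $t,\dots,n$.

We use the following notation at time $t$, adding a time subscript when needed. Put $A=V_t(c_t-1)$ and $B=V_t(c_t+1)$, and define $M^\circ\ge0$ by
$$
M=\langle H_t,V_t\rangle=M^\circ+xA+yB.
$$
The two possible values of $\langle\widetilde H_t,V_t\rangle$ are
$$
M^{(1)}=M^\circ+(x+y)A,\qquad M^{(2)}=M^\circ+(x+y)B.
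$$
With $r_i=M^{(i)}/M$, we have $w_1r_1+w_2r_2=1$. The Jensen gap is
$$
\gamma=-\sum_iw_i\log r_i=\sum_iw_i(r_i-1-\log r_i)\ge0 .
$$

**Theorem 4.1.** *If the process starts from $(H,c)$ at time $t$, then*
$$
\mathcal F_t(H)-\mathcal F_t(H^c)=\Gamma:=\sum_{j=t}^n\mathbb E\gamma_j .
$$

*Proof.* We have $\langle\widetilde H_j,V_j\rangle=M_{j+1}$ for $j<n$. Hence the sum telescopes to
$$
\Gamma=\mathcal F_t(H)-\mathbb E\log\langle\widetilde H_n,V_n\rangle .
$$
Let $\widehat H_j=H_j^{c_j}$. Define $\iota(z)=z-2$ for $z\le c_{j+1}$ and $\iota(z)=z$ for $z>c_{j+1}$. This maps row $j$ bijectively onto row $j$ with the site $c_{j+1}$ removed. In both cases of the construction, $\widetilde H_j\circ\iota=\widehat H_j$.

Put $\omega'(z)=\omega(j,\iota(z))$. Conditionally on $(\widehat H_j,c_{j+1})$, this is an i.i.d. row with the law of row $j$. For $j<n$, we claim that
$$
\widehat H_{j+1}(z)=\omega'(z-1)\widehat H_j(z-1)+\omega'(z+1)\widehat H_j(z+1).
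$$
For $z\ne c_{j+1}+1$, this follows directly from the definitions. For $z=c_{j+1}+1$, the left side is $H_{j+1}(c_{j+1}-1)+H_{j+1}(c_{j+1}+1)$. Since $\widetilde H_j(c_{j+1})=0$, these two sites receive mass only from $c_{j+1}-2$ and $c_{j+1}+2$ respectively, which gives the right side.

By (4.1), $\mathbb E\,\mathcal F_j(\widehat H_j)$ is therefore constant in $j$. At time $n$ we have $\langle\widetilde H_n,V_n\rangle=\langle\widehat H_n,\omega'\rangle$. Thus $\mathbb E\log\langle\widetilde H_n,V_n\rangle=\mathbb E\,\mathcal F_n(\widehat H_n)=\mathcal F_t(H^c)$. ∎

This proves Theorem 2.4. By conditioning, both results also apply when $H$ depends on the rows before $t$.

To bound $\Gamma$ from below, we follow the fraction of mass to the left of the cut. Let
$$
L=\sum_{z<c_t}H_t(z)V_t(z),\qquad p=\frac LM,\qquad \varphi(p)=p(1-p).
$$
No mass crosses the empty site $c_{t+1}$ under $T_t$. So for $t<n$, the two possible values of $p_{t+1}$ are
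$$
p^{(1)}=\frac{L+yA}{M^{(1)}},\qquad p^{(2)}=\frac{L-xA}{M^{(2)}} .
$$
Finally, set
$$
D=\varphi(p)-\sum_iw_i\varphi(p^{(i)}),\qquad Q=\frac{xyB^2}{(M^{(2)})^2},\qquad\theta=\frac{|A-B|}{\max(A,B)} .
$$

**Lemma 4.1.** *There is an absolute constant $C$ such that, for every $\delta\in(0,1/4]$,*
$$
\gamma\ge\tfrac12\theta^2Q,\qquad D\le(1+C\delta)Q+C\delta^{-2}\gamma .
$$

*Proof.* Assume $x+y>0$, since otherwise $\gamma=D=Q=0$. The two-point variable $M^{(i)}$ has mean $M$ and variance $xy(A-B)^2$. Taylor's theorem gives
$$
\gamma\ge\frac{xy(A-B)^2}{2\max(M^{(1)},M^{(2)})^2}.
$$
The function $b\mapsto b/(M^\circ+(x+y)b)$ is nondecreasing, and the first inequality follows.

For the second, let $\Delta_i=p^{(i)}-p$ and $U=(1-p)A+pB$. Direct calculation gives
$$
r_1\Delta_1=\frac{yU}M,\qquad r_2\Delta_2=-\frac{xU}M,\qquad r_i-1=\frac{A-B}U\,r_i\Delta_i. \tag{4.2}
$$
In particular $\sum_iw_ir_i\Delta_i=0$. Expanding the quadratic $\varphi$, we obtain
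$$
D=\sum_iw_i\big[\Delta_i^2+(1-2p)(r_i-1)\Delta_i\big]. \tag{4.3}
$$

Suppose that $\theta\le\delta$. Then $A,B,U$ agree up to factors $1+O(\delta)$, and so do $M,M^{(1)},M^{(2)}$. By (4.2) and (4.3),
$$
D\le(1+C\delta)\sum_iw_i(r_i\Delta_i)^2=(1+C\delta)\frac{xyU^2}{M^2}\le(1+C'\delta)Q .
$$

Suppose instead that $\theta>\delta$. Then (4.2) gives $r_i|\Delta_i|\le|r_i-1|/\delta$. Since also $|\Delta_i|\le1$, considering separately $r_i\ge1/2$ and $r_i<1/2$ shows that
$$
|\Delta_i|\le2\delta^{-1}\min(1,|r_i-1|).
$$
Now $r-1-\log r\ge\frac14\min\big(|r-1|,(r-1)^2\big)$ for all $r>0$. Thus (4.3) gives $D\le24\delta^{-2}\gamma$. ∎

The quantity $Q$ does not depend on $\omega(t,c_t-1)$, while $A$ is proportional to this weight and $\theta=1-e^{-|\log(A/B)|}$. Averaging over this one weight shows that, if row $t$ has the law of a constant times $e^{\beta\xi}$, then
$$
\mathbb E\gamma_t\ge\tfrac12\kappa(\beta)\,\mathbb EQ_t. \tag{4.4}
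$$

We also need $p_n$ to be close to $0$ or $1$. We arrange this by giving the last row a very heavy tail. For $\alpha\in(0,1)$, call row $n$ *$\alpha$-stable* if its weights have Laplace transform $e^{-s^\alpha}$. Such weights have integrable logarithms.

**Lemma 4.2.** *Suppose that row $n$ is $\alpha$-stable, and that for some $k>0$ we have $\mathbb E\gamma_j\ge k\,\mathbb EQ_j$ for all $t\le j<n$. Then for every $\delta\in(0,1/4]$,*
$$
\mathbb E\varphi(p_t)\le\alpha+\Big(\frac{1+C\delta}k+\frac C{\delta^2}\Big)\Gamma .
$$

*Proof.* We have $\mathbb ED_j=\mathbb E\varphi(p_j)-\mathbb E\varphi(p_{j+1})$. By Lemma 4.1, it remains to show that $\mathbb E\varphi(p_n)\le\alpha$.

Given $(H_n,c_n)$, the variables $L$ and $L'=M-L$ are independent. Their Laplace transforms are $e^{-ls^\alpha}$ and $e^{-l's^\alpha}$ for some $l,l'\ge0$ with $l+l'>0$. Conditionally, therefore,
$$
\mathbb E\frac{LL'}{(L+L')^2}=\int_0^\infty s\,\mathbb E[Le^{-sL}]\,\mathbb E[L'e^{-sL'}]\,ds=\frac{\alpha\,ll'}{(l+l')^2}\le\alpha. \qquad∎
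$$

## 5. Local estimates at weak disorder

This section improves the constant in (4.4) for small $\beta$. Here and in Section 7, we rescale $\beta$ so that $\sigma=1$. We also divide the weights by their mean, which does not affect $f^+-f$.

Call a family of positive random variables $\omega=\omega_\beta$ *regular* if $\mathbb E\omega=1$ and, for every $k$,
$$
\|\omega-1\|_k+\|\omega^{-1}-1\|_k=O(\beta)\quad\text{as }\beta\to0.
$$
The weights $e^{\beta\xi}/\mathbb Ee^{\beta\xi}$ are regular, with variance $\beta^2+O(\beta^3)$.

Fix $m$, and condition on all the weights outside a strip of at most $2m$ rows, inside which the weights are regular. For a partition function $P$, let $\overline P$ be its conditional mean, obtained by setting the random weights in the strip equal to $1$.

The ratio $X=P/\overline P$ is a convex combination of products of at most $2m$ distinct weights. Minkowski's inequality bounds $\|X-1\|_k$, and convexity bounds $\|X^{-1}\|_{2k}$. Hence, for small $\beta$,
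$$
\|X-1\|_k+\|X^{-1}-1\|_k\le C_{k,m}\beta, \tag{5.1}
$$
uniformly in the conditioning. By Hölder's inequality, any fixed product of such ratios and their reciprocals is $1+O_m(\beta)$ in conditional $L^2$.

Let $S$ be simple random walk, and put $q_j(z)=\mathbb P_0(S_j=z)$. Call $h$ *harmonic up to time $m$* if it is a nonnegative function on
$$
\{(j,z):0\le j\le m,\ |z|\le j+1,\ j+z\text{ odd}\}
$$
with $h_j(z)=\frac12\big(h_{j+1}(z-1)+h_{j+1}(z+1)\big)$ for $j<m$, and with $\max(h_0(-1),h_0(1))=1$. Set
$$
\mathcal E_m(h)=\sum_{j<m}\sum_z\big(q_j(z+1)-q_j(z-1)\big)^2h_j(z)^2 .
$$
For the constant function, Parseval's identity gives
$$
\mathcal E_\infty(1)=\frac1{2\pi}\int_{-\pi}^\pi4\sin^2s\sum_{j\ge0}\cos^{2j}s\,ds=4. \tag{5.2}
$$

**Lemma 5.1.** *For every $\delta>0$ and $K\in\mathbb N$, there is $m>K$ such that every $h$ harmonic up to time $m$ satisfies at least one of the following:*

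1. $\mathcal E_m(h)\ge1/\delta$;
2. $|h_j(z)-1|\le\delta$ *at all points of its domain with $j\le K$.*

*Proof.* Suppose that both alternatives fail along a sequence with $m\to\infty$. Since $h_j(z)\le2^j$, a subsequence converges to a function $h\not\equiv1$ which is harmonic for all times and has $\mathcal E_\infty(h)\le1/\delta$.

Let $b=(h_0(-1)+h_0(1))/2$. To each path of $j+1$ steps from $0$ to $z$, assign probability $2^{-j-1}h_j(z)/b$. These probabilities are consistent, and they define a walk $S'$ with exchangeable increments. By de Finetti's theorem, $S'_j/j$ converges almost surely. The limit is not almost surely zero, since otherwise $S'$ would be simple random walk and $h\equiv1$.

The identity $q_j(z-1)-q_j(z+1)=2z\,q_{j+1}(z)/(j+1)$ gives
$$
\sum_z|q_j(z+1)-q_j(z-1)|\,h_j(z)=\frac{2b\,\mathbb E|S'_{j+1}|}{j+1},
$$
and this has a positive limit. The sum has at most $j+2$ terms. By Cauchy–Schwarz, the $j$-th term of $\mathcal E_\infty(h)$ is at least $c/j$ for large $j$. This contradicts $\mathcal E_\infty(h)<\infty$. ∎

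Return to the process of Section 4 at a time $t\le n-m$. Suppose that each of the rows $t,\dots,t+m-1$ has inverse temperature $\beta$ or $3\beta$. Let $\mathcal G$ be generated by $(H_t,c_t)$ and the rows from $t+m$ on. Define
$$
h_j(z)=\frac{2^j\,\overline V_{t+j}(c_t+z)}{\max(\overline A,\overline B)},\qquad 0\le j\le m. \tag{5.3}
$$
This function is $\mathcal G$-measurable and harmonic up to time $m$.

**Lemma 5.2.** *For all sufficiently small $\beta$, depending on $m$,*
$$
\mathbb E[\gamma_t\mid\mathcal G]\ge\tfrac12\beta^2\big(\mathcal E_m(h)-C_m\beta\big)\,\mathbb E[Q_t\mid\mathcal G].
$$

*Proof.* All expectations and norms in this proof are conditional on $\mathcal G$. By homogeneity and translation, assume that $\max(\overline A,\overline B)=1$ and $c_t=0$.

The difference $A-B$ is multilinear in the centred weights of the strip. The coefficient of the linear term $\omega(t+j,z)-1$ is $(q_j(z+1)-q_j(z-1))h_j(z)$. Orthogonality gives
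$$
\mathbb E(A-B)^2\ge(\overline A-\overline B)^2+(1-C\beta)\beta^2\mathcal E_m(h).
$$
By (5.1), we also have $\|A-B\|_4\le|\overline A-\overline B|+C_m\beta$.

Let $Q^*=xy(\overline B/\overline{M^{(2)}})^2$. Lemma 4.1 gives $\gamma\ge\frac12Q^*(A-B)^2\,\Xi$, where
$$
\Xi=\Big(\frac{B/\overline B}{M^{(2)}/\overline{M^{(2)}}}\Big)^2\max\Big(\frac A{\overline A},\frac B{\overline B}\Big)^{-2}.
$$
By (5.1), $\|\Xi-1\|_2\le C_m\beta$. Since $\mathcal E_m(h)\le C_m$, for small $\beta$ we get
$$
\mathbb E[(A-B)^2\Xi]\ge\mathbb E(A-B)^2-C_m\beta\|A-B\|_4^2\ge\beta^2\big(\mathcal E_m(h)-C_m\beta\big).
$$
Finally, $\mathbb EQ=(1+O_m(\beta))Q^*$ by (5.1). ∎

The last lemma of this section says that mass cannot concentrate on the wall. If all weights equal $1$ and $u=0$, the $m$-step half-space paths from $y$ to $z$ have total weight $2^m\mathbb P_y(|S_m|=z)$. Wall rewards in $[0,m^{-1}\log2]$ change this by a factor of at most $2$.

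**Lemma 5.3.** *There is an absolute constant $c>0$ such that, for all $m\ge1$, $y\ge0$ and even $z\in[0,\sqrt m]$,*
$$
\mathbb P_y(|S_m|=z)\ge c\,\mathbb P_y(|S_m|=0),\qquad\mathbb P_z(|S_m|=y)\ge c\,\mathbb P_0(|S_m|=y).
$$

*Proof.* Assume that $y$ has the parity of $m$, since otherwise all four probabilities vanish. Both left sides are at least $q_m(z-y)$, and both probabilities on the right are at most $2q_m(y)$.

If $y>\sqrt m$, then $|z-y|\le y$, so $q_m(z-y)\ge q_m(y)$. If $y\le\sqrt m$, then both $q_m(z-y)$ and $q_m(y)$ are of order $m^{-1/2}$. ∎

## 6. Proof of Theorems 2.1 and 2.3

Fix $u\ge0$ and an even $n$. Put $\lambda=e^u$ and $\varepsilon=2(\lambda-1)$. For $0\le s\le n$, let the wall act only up to time $s$:
$$
W_s=\sum_{\pi:\ \pi_0,\dots,\pi_s\ge0}(2\lambda)^{\#\{t<s:\,\pi_t=0\}}\prod_{t=0}^n\omega(t,\pi_t),\qquad F_s=\mathbb E\log W_s.
$$
The sum is over paths of length $n$ with a free endpoint.

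It is standard that the point-to-line free energy equals $f$; see [6]. Indeed, symmetry and superadditivity bound the expected logarithm of each point-to-point partition function by $nf$, and these $n+1$ logarithms concentrate. Thus $F_0=nf+o(n)$. Also $W_n\ge\omega(n,0)Z_n^+(u)$, so
$$
f^+(u)-f\le\limsup_{n\to\infty}\frac1n\sum_{s<n}(F_{s+1}-F_s). \tag{6.1}
$$
The bound (6.1) remains true if a bounded number of final rows are given other fixed laws with integrable logarithms. This changes $F_0$ and $F_n$ by $o(n)$, because the maximum of $n+1$ i.i.d. integrable variables has mean $o(n)$.

If $s$ is odd, then $W_{s+1}=W_s$. Let $s$ be even and put $t=s+1$. Let $G(z)$ be the total weight of half-space paths ending at $(s,z)$, including the weight in row $s$ and the wall factors before time $s$.

Start the process of Section 4 at time $t$ from
$$
H(z)=G(z-1)+G(z+1),\qquad c=0 .
$$
In the rest of this section, symbols without a time subscript refer to this starting time. We have $x=G(0)$ and $y=G(0)+G(2)$, so $0<x\le y$. With $R=M^\circ+yB$,
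$$
W_s=M=R+xA,\qquad W_{s+1}=R+(2\lambda-1)xB,\qquad M^{(2)}=R+xB. \tag{6.2}
$$
Since $H$ vanishes to the left of $-1$, we have $p=xA/M$ and $\langle H^c,V_t\rangle=M^{(2)}$. Theorem 4.1 therefore gives
$$
\Gamma=\mathbb E\log\big(M/M^{(2)}\big).
$$

**Lemma 6.1.** *Let $X=\mathbb E[-\log(1-p)]$. Then*
$$
F_{s+1}-F_s\le\min(u,\ \varepsilon X-\Gamma). \tag{6.3}
$$
*Moreover, with an absolute constant $C$,*
$$
p^2\le16(Q+\gamma),\qquad-\log(1-p)\le\varphi(p)+C(p^2+\gamma). \tag{6.4}
$$

*Proof.* Since $xB\le R$, (6.2) gives $W_{s+1}\le\lambda M^{(2)}$. Hence $F_{s+1}-F_s\le u-\Gamma\le u$.

Next, $(1+\varepsilon)M^{(2)}=W_{s+1}+\varepsilon R$ and $R=(1-p)M$. Concavity of the logarithm gives
$$
\log\frac{W_{s+1}}M\le(1+\varepsilon)\log\frac{M^{(2)}}M-\varepsilon\log(1-p).
$$
Taking expectations and using $\Gamma\ge0$ proves (6.3).

For (6.4), note that $M^{(2)}\le2R$. If $A\le2B$, then $p\le2/3$ and $p\le4xB/M^{(2)}$, so $p^2\le16Q$.

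If $A>2B$, then $1-r_2=x(A-B)/M\ge p/2$. Since $w_2\ge1/2$,
$$
\gamma\ge\tfrac12(r_2-1-\log r_2)\ge\tfrac14(1-r_2)^2\ge p^2/16 .
$$
This proves the first inequality in (6.4).

The second is immediate when $p\le2/3$. When $p>2/3$, we use $1-p\ge r_2/2$ and $-\log r_2\le1+2\gamma$ to get $-\log(1-p)\le2+2\gamma\le C(p^2+\gamma)$. ∎

*Proof of Theorem 2.1.* Make row $n$ $\alpha$-stable, and write $\kappa=\kappa(\beta)\le1$. By (4.4), Lemma 4.2 applies with $k=\kappa/2$ and $\delta=1/4$. Together with (6.4) and another use of (4.4), it gives
$$
X\le\alpha+C\Gamma/\kappa .
$$
Take $u=c\kappa$, with the absolute constant $c$ small enough that $C\varepsilon\le\kappa$. Then (6.3) gives $F_{s+1}-F_s\le\varepsilon\alpha$ for every $s$. By (6.1), $f^+(u)-f\le\varepsilon\alpha$. Letting $\alpha\to0$ proves the theorem. ∎

*Proof of Theorem 2.3.* By Theorem 2.1, we may assume for the first claim that $u=\tau\beta-\log2$ is nonnegative. Give all rows the law of $e^{\beta\xi}$. For $\mu>0$, define
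$$
I(\mu)=\mathbb E\log\Big(1+\frac{\mu xB}R\Big),\qquad J(\mu)=\mathbb E\log\Big(1+\frac{\mu xA}R\Big).
$$
By (6.2), $F_{s+1}-F_s=I(2\lambda-1)-J(1)$. We use three inequalities.

First, apply Theorem 2.4 to $H$ with its entry $x$ replaced by $\mu x$. This gives $I(\mu)\le J(\mu)$.

Second, (2.2) implies $\mathbb Eg(\xi+1)\le\tau^{-1}\mathbb Eg(\xi)$ for every increasing function $g$ with $g(-\infty)=0$. The ratio $xA/R$ is $e^{\beta\xi(t,-1)}$ times an independent factor. Hence $J(e^\beta)\le\tau^{-1}J(1)$.

Third, for $0<\mu\le\mu'$, the ratio $\log(1+\mu w)/\log(1+\mu'w)$ is nondecreasing in $w>0$. This follows by logarithmic differentiation, since $v/((1+v)\log(1+v))$ is decreasing in $v$. As $xB/R\le1$ and $2\lambda=e^{\tau\beta}$, we obtain
$$
I(2\lambda-1)\le\frac{\log(2\lambda)}{\log(1+e^\beta)}\,I(e^\beta)\le\tau I(e^\beta).
$$

Combining the three inequalities gives $I(2\lambda-1)\le J(1)$. So $f^+(u)=f$ by (6.1).

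For the second claim, counting paths shows that $f/\beta\to\ell$ and $f^+(\beta v)/\beta\to\ell^+(v)$ as $\beta\to\infty$. If $v<\tau$, then $\beta v\le u_c(\beta)$ for large $\beta$, so $\ell^+(v)=\ell$. The case $v=\tau$ follows by continuity. ∎

## 7. The critical point at weak disorder

We now prove Theorem 2.2, with the normalizations of Section 5. We begin with the lower bound on the critical point.

**Theorem 7.1.** *If $0<a<1$, then $f^+(a\beta^2)=f$ for all sufficiently small $\beta$.*

*Proof.* Let $\delta\in(0,1/4]$ be small, depending on $a$. By (5.2), we can choose $K\ge\delta^{-2}$ with $\mathcal E_K(1)\ge4-\delta$. Take $m$ from Lemma 5.1.

Below, $C$ is absolute, and $\beta$ is small in terms of $\delta$, $m$ and the law of $\xi$, but independently of $n$ and $\alpha$. Give the rows $n-m,\dots,n-1$ inverse temperature $3\beta$, and make row $n$ $\alpha$-stable. We use the replacement of Section 6 with $u=a\beta^2$.

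In either alternative of Lemma 5.1, we have $\mathcal E_m(h)\ge4-9\delta$. So Lemma 5.2 gives
$$
\mathbb E\gamma_j\ge(2-5\delta)\beta^2\,\mathbb EQ_j \tag{7.1}
$$
for $j\le n-m$. For $n-m<j<n$, the same inequality follows from (4.4) and (2.1) at inverse temperature $3\beta$.

Now let $s\ge m$ be even, with $t=s+1\le n-m$. We claim that, at the starting time $t$,
$$
\mathbb Ep^2\le C\delta\,\mathbb Ep+C\delta\beta^{-2}\,\mathbb E\gamma. \tag{7.2}
$$
Let $h$ be given by (5.3), and let $\mathcal A=\{\mathcal E_m(h)\ge1/\delta\}$. This event depends only on the rows from $t+m$ on. Lemma 5.2 gives $\mathbb E[Q;\mathcal A]\le3\delta\beta^{-2}\mathbb E\gamma$. Hence, by (6.4),
$$
\mathbb E[p^2;\mathcal A]\le C\delta\beta^{-2}\,\mathbb E\gamma .
$$

On $\mathcal A^c$, condition on all rows outside $[t-m,t+m)$. The second alternative of Lemma 5.1 holds. Formula (5.3) defines $h$ at every site, and for odd $1\le z\le K+1$ it gives
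$$
\frac{\overline V_t(z)}{\max(\overline A,\overline B)}=\sum_{z'}q_K(z'-z)h_K(z')\ge(1-\delta)\,\mathbb P_0(S_K\le0)\ge\frac38 .
$$
By Lemma 5.3, $\overline G(z)\ge c\,\overline x$ for even $0\le z\le\sqrt m$. Consequently,
$$
\overline M\ge\sum_{\substack{0\le z\le\sqrt K\\ z\text{ even}}}\overline G(z)\,\overline V_t(z+1)\ge c\sqrt K\ \overline x\,\overline A .
$$
So $p^*=\overline x\,\overline A/\overline M$ is at most $C\delta$. By (5.1), the conditional means of $p$ and $p^2$ are $(1+O_m(\beta))p^*$ and $(1+O_m(\beta))(p^*)^2$. Therefore $\mathbb E[p^2;\mathcal A^c]\le C\delta\,\mathbb Ep$, which proves (7.2).

Combine (6.4), (7.2) and Lemma 4.2, using (7.1) and $\mathbb Ep\le X$. This gives
$$
X\le\alpha+\Big(\frac{1+C\delta}{2\beta^2}+\frac C{\delta^2}\Big)\Gamma+C\delta X .
$$
For small $\delta$ and then small $\beta$, it follows that
$$
X\le2\alpha+\frac{1+C\delta}{2\beta^2}\,\Gamma .
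$$
Here $\varepsilon=2a\beta^2(1+o(1))$. If $\delta$ is chosen so that $a(1+C\delta)<1$, then (6.3) gives $F_{s+1}-F_s\le2\varepsilon\alpha$.

Each of the $O(m)$ remaining even values of $s$ contributes at most $u$, again by (6.3). So (6.1) gives $f^+(u)-f\le2\varepsilon\alpha$, and we let $\alpha\to0$. ∎

It remains to compute the free energy above the critical point. We do this by replacing the weights, one site at a time, with those of the log-gamma polymer.

As a function of one weight $\omega$, a partition function is a positive multiple of $1+\rho(\omega-1)$, where $\rho\in[0,1]$ is independent of $\omega$. For regular $\omega$, Taylor's theorem gives
$$
\mathbb E\log(1+\rho(\omega-1))=-\rho^2\Big(\tfrac12\operatorname{Var}\omega+O(\beta^3)\Big), \tag{7.3}
$$
uniformly in $\rho\in[0,1]$. Indeed, the remainder is at most $\rho^3|\omega-1|^3\max(1,\omega^{-3})$.

Thus, for a sufficiently large constant $C_1$, replacing a regular weight by one whose variance is larger by at least $C_1\beta^3$ cannot increase the expected logarithm. On the wall, a stronger statement holds.

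**Lemma 7.1.** *Let the bulk weights be i.i.d. and regular, let $\omega$ and $\zeta$ be regular, and let $0\le a<a'$. For small $\beta$, the half-space free energy with total wall weights distributed as $2e^{a\beta^2}\omega$ is at most the one with total wall weights distributed as $2e^{a'\beta^2}\zeta$.*

*Proof.* Exchange the wall weights one at a time. At a given step, let $\rho$ be the polymer probability of the site $(t,0)$ being exchanged, computed with its weight set to $2e^{a\beta^2}$. Put $\chi=e^{(a'-a)\beta^2}$. Then
$$
1+\rho(\chi\zeta-1)=(1+\rho(\chi-1))(1+\rho'(\zeta-1)),\qquad\rho'=\frac{\rho\chi}{1+\rho(\chi-1)}\le\min(1,2\rho).
$$
We have $\log(1+\rho(\chi-1))\ge\rho\log\chi$ and $\mathbb E\log(1+\rho(\omega-1))\le0$. By (7.3), the exchange therefore increases the expected logarithm by at least
$$
\beta^2\big((a'-a)\,\mathbb E\rho-C\,\mathbb E\rho^2\big).
$$

If $m\le t\le n-m$, condition on the rows outside $(t-m,t+m)$. Apply Lemma 5.3 on both sides of time $t$. With the random weights in the strip set to $1$, each even site of $[0,\sqrt m]$ is at least a constant times as likely as $0$. So in that environment $\rho\le Cm^{-1/2}$.

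By (5.1), it follows that $\mathbb E\rho^2\le Cm^{-1/2}\,\mathbb E\rho$ for small $\beta$. For a large fixed $m$, all these exchanges therefore have a nonnegative effect. The other $O(m)$ sites do not affect the free energy. ∎

We use two known results. Let $\Psi$ be the digamma function, and let $\operatorname{Gamma}^{-1}(k)$ denote the law of the reciprocal of a gamma variable with shape $k$ and rate $1$.

- With i.i.d. $\operatorname{Gamma}^{-1}(2\nu)$ weights, the full-space free energy per step in the diagonal direction is $-\Psi(\nu)$. This is due to Seppäläinen [20].
- With $\operatorname{Gamma}^{-1}(2\nu)$ bulk weights and total wall weights $\operatorname{Gamma}^{-1}(\nu+b)$, where $-\nu<b<0$, the half-space wall-to-wall free energy per step is $-\frac12\big(\Psi(\nu+b)+\Psi(\nu-b)\big)$. This is due to Imamura, Mucciconi and Sasamoto [14]; see also [8, Section 1.1.1].

*Proof of Theorem 2.2.* Let $\zeta_k$ be $k-1$ times a $\operatorname{Gamma}^{-1}(k)$ variable. It has mean $1$ and variance $1/(k-2)$. The formulas for gamma moments show that it is regular when $k$ is of order $\beta^{-2}$.

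Define $\nu_\pm$ by
$$
\frac1{2\nu_\pm-2}=\beta^2\pm C_2\beta^3,
$$
where $C_2$ is a large constant. By (7.3), replacing our weights by $\zeta_{2\nu_+}$ lowers the free energy, and replacing them by $\zeta_{2\nu_-}$ raises it. For either choice of $\nu$, the full-space free energy is
$$
\log(2\nu-1)-\Psi(\nu)=\log2-\frac1{24\nu^2}+O(\nu^{-3})=\log2-\frac{\beta^4}6+O(\beta^5).
$$
The same expansion therefore holds for $f$, in agreement with [18].

Now fix $a>1$ and put $\lambda=e^{a\beta^2}$. For $\nu=\nu_\pm$, define $b$ by $2\lambda(\nu+b-1)=2\nu-1$. Then
$$
b=\tfrac12-\big(\nu-\tfrac12\big)(1-\lambda^{-1})\longrightarrow\frac{1-a}2<0 .
$$
Let $g_\pm(a)$ be the half-space free energy with bulk weights $\zeta_{2\nu}$ and total wall weights $2\lambda\zeta_{\nu+b}$. After division by $2\nu-1$, these are exactly the weights of the half-space log-gamma polymer. Since $\Psi''(\nu)\sim-\nu^{-2}$,
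$$
g_\pm(a)=\log(2\nu-1)-\tfrac12\big(\Psi(\nu+b)+\Psi(\nu-b)\big)=f+\Big(\tfrac12(a-1)^2+o(1)\Big)\beta^4 .
$$

For $1<a_1<a<a_2$, we use (7.3) in the bulk and Lemma 7.1 on the wall to obtain, for small $\beta$,
$$
g_+(a_1)\le f^+(a\beta^2)\le g_-(a_2).
$$
Let $\beta\to0$, and then let $a_1,a_2\to a$. This proves the free energy limit for $a>1$. The limit for $a\le1$ follows from monotonicity and $f^+\ge f$.

In particular, for every $a>1$ we have $u_c(\beta)\le a\beta^2$ for all small $\beta$. Together with Theorem 7.1, this gives $u_c(\beta)/\beta^2\to1$. ∎
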